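\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}\newcommand{\Fp}{\mathbf F_p}
\newcommand{\g}{\mathfrak g}\newcommand{\uu}{\mathfrak u}
\newcommand{\bb}{\mathfrak b}\newcommand{\nn}{\mathfrak n}
\newcommand{\lat}{\mathfrak L}\newcommand{\mir}{\mathcal M}
\newcommand{\UU}{\mathcal U}\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathrm e}\newcommand{\bn}{\mathbf n}
\def\Re{\mathop{\mathrm{Re}}}
\def\labelenumi{{\rm(\roman{enumi})}}

\title{On explicit Whittaker functions and subconvexity in fractional depth}
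\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_N$ over
$\QQ$, spherical at infinity with bounded parameters and ramified at one
prime $p$, where it is supercuspidal of conductor $p^c$. We prove the
subconvex bound $L(\frac12,\pi)\ll p^{c/4-\delta}$, as $p\to\infty$, for each
fixed $c>N$ prime to $N$, and for many other $c$. This covers the simple
supercuspidal representations for every $N$, and all supercuspidal
representations of non-integral depth when $N$ is prime. We also treat the
Rankin--Selberg convolution of $\pi$ with a fixed cusp form on $\GL_N$. The
explicit Whittaker functions of Paskunas and Stevens reduce the problem to a
short character sum on a local ring with $p^2$ or $p^3$ elements, which we
estimate by the method of Burgess and the geometry of numbers.
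\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
\def\theprop{\Alph{prop}}

Let $N\ge2$, let $G=\GL_N$ and let $p$ be a prime. Throughout, $\pi$ is a
cuspidal automorphic representation of $G(\Ad_\QQ)$ with trivial central
character, unramified at all primes other than $p$, and $\pi_\infty$ is
spherical with parameters in a fixed bounded set. We suppose that
$\sigma=\pi_p$ is supercuspidal, of conductor $C=p^c$. Its depth is then
$r=c/N-1$ (see \cite{bu}). The convexity bound is
$L(\frac12,\pi)\ll C^{1/4+\varepsilon}$, and the subconvexity problem in the
level aspect asks for a smaller exponent.

For $N=2$ this problem is solved \cite{dfi,mv}, and Yang \cite{yang} has
reached the Weyl exponent when $\sigma$ is simple supercuspidal. For general
$N$, Nelson \cite{ne} treated the spectral aspect. His method was carried to
a finite place by Marshall \cite{ma} and Hu and Nelson \cite{hn1} for unitary
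groups, and by Hu and Nelson \cite{hn2} for standard $L$-functions. The last
of these is the closest result to ours. It requires $\pi_p$ to be `uniform'
at an even principal level $p^{2m}$, which corresponds to conductor
$p^{2mN}$. (See also \cite{mi} for certain symmetric squares.)

These works on general $N$ amplify a period on $\GL_N\times\GL_{N-1}$, and this does not
seem to help when $r$ is a small fraction. For instance, if $\sigma$ is simple
supercuspidal, so that $r=1/N$ and $C=p^{N+1}$, the smallest natural family
containing $\pi$ has about $p^{(N-1)(N+2)/2}$ members. Even the Lindel\"of
hypothesis on average for the $2(N-1)$-th moment then gives only
$p^{(N+2)/4}$, which is worse than convexity. Our aim is to obtain
subconvexity for such representations (Theorem~\ref{IC}). We assume:
\begin{equation}\tag{H}\label{H}
r>0\text{ and, writing $r=k/e$ in lowest terms, either $k$ is odd or $e=N$.}
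\end{equation}

Paskunas and Stevens \cite{ps} attach to the type of $\sigma$ a Whittaker
function whose restriction to the mirabolic subgroup $\mir$ is a character on
a small set and zero elsewhere. They use it to evaluate a
$\GL_N\times\GL_N$ zeta integral as a volume, the second representation having
the same simple character as the first (see also \cite{km}). We use this idea
with an \emph{unramified} second representation. It has a Whittaker function
with the same restriction to $\mir$, and the discrepancy between the two is a
function of the last row alone. Our first result, in \S\ref{ring}, identifies
this function.

\begin{thm}\label{IA}
Suppose that \eqref{H} holds and $p$ is odd. There exist a lattice
$\lat\subset\QQ_p^N$, a surjective homomorphism $x\mapsto\bar x$ from $\lat$
to a local $\Fp$-algebra $A$ of dimension $D\in\{2,3\}$, and a character
$\chi$ of $A^\times$, with the following properties. The pair $(A,\chi)$ is
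primitive (Definition~\ref{primitive}) and
$$\vol(\lat)=C^{-N/2}p^{D/2}.$$
Moreover, let $\Phi_p(x)=\chi(\bar x)$, extended by zero. Then $\sigma$ and
each unramified principal series have Whittaker functions $W$ and $W_s$,
whose restrictions to $\mir$ have the same square norm $V$, such that
$$\int_{U\backslash G}W(g)W_s(g)\Phi_p(\ee_Ng)|\det g|^{1/2}dg
=Z_p,\qquad Z_p\asymp V\vol(\lat),$$
with $Z_p$ independent of $s$.
\end{thm}

The theta series of $\Phi_p$ is, in the range that matters, a sum of about
$|A|^{1/2}$ values of $\chi$ over the points of a lattice of rank $N$. The
trivial bound for this sum gives exactly the convexity bound. In
\S\ref{sums} we improve on it whenever three associated lattices have no
unusually short vector. For a lattice $\Lambda\subset\RR^N$ with first minimum
$\lambda_1$, put $T(\Lambda)=\mathrm{covol}(\Lambda)^{1/N}/\lambda_1$.

\begin{thm}\label{IB}
There exists $\eta=\eta(N)\in(0,\frac1{100N})$ with the following property.
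Let $(A,\chi)$ be a primitive pair, let $Q=|A|^{1/2}$ and $R=Q^{1/N}$. Let
$\Lambda\subset\RR^N$ be a lattice of covolume $1$, with a surjective
homomorphism $v\mapsto\bar v$ onto $A$. Let $\Lambda_1$ be the inverse image of
the maximal ideal and $\Lambda_2$ the kernel. If $T(\Lambda)$, $T(\Lambda_1)$
and $T(\Lambda_2)$ are at most $p^\eta$, and $Rp^{-\eta}\le R'\le Rp^\eta$,
then
$$\sum_{v\in\Lambda}\chi(\bar v)\exp(-\pi|v|^2/R'^2)\ll_N Qp^{-\eta}.$$
\end{thm}

A cusp form has little mass on the lattices excluded here, by the
Rankin--Selberg method. In \S\ref{appl} we deduce our main result.

\begin{thm}\label{IC}
There exists $\delta=\delta(N)>0$ such that, if \eqref{H} holds, then
$$L(\tfrac12,\pi)\ll C^{1/4+\varepsilon}p^{-\delta}.$$
Moreover, if $\tau$ is a fixed cuspidal representation of $G(\Ad_\QQ)$ with
trivial central character, spherical at every place, then
$$L(\tfrac12,\pi\times\tau)\ll_\tau (C^N)^{1/4+\varepsilon}p^{-\delta}.$$
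The implied constants do not depend on $p$ or $c$.
\end{thm}

\begin{cor}
For fixed $c$ and $p\to\infty$, both bounds are subconvex in each of the
following cases:
\begin{enumerate}
\item $\sigma$ is simple supercuspidal, where we get
$L(\frac12,\pi)\ll p^{(N+1)/4-\delta+\varepsilon}$;
\item $c$ is prime to $N$;
\item $N$ is prime, or a power of $2$, and $\sigma$ has non-integral depth.
\end{enumerate}
\end{cor}

As far as we know, these cases are new for every $N\ge3$. We point out the
limits of the result. The saving is a power of $p$, so it is a power of $C$
only when $c$ is bounded. Depths with $k$ even and $e<N$ are not covered. We
have not tried to optimise $\delta$.

\smallskip

Several ideas in the proof come from elsewhere. Bounding an $L$-function by
the norm of a product of automorphic forms goes back to Sarnak \cite{sa}, and
was developed in \cite{br,mv}. Blomer \cite{bl} studied the archimedean
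analogue of Theorem~\ref{IB}, the size of Epstein zeta functions. We reach the
standard $L$-function through a wave packet of Eisenstein series, as Nelson
\cite{ne} does, though we need only its $L^2$-norm. The shifts in
\S\ref{sums} are those of Burgess \cite{bur}, and successive minima were used
in this setting by Konyagin \cite{ko}. The averaging in
Proposition~\ref{super} is the usual construction of Howe vectors; a related
existence theorem is proved in \cite{abn}.

\smallskip

The paper is arranged as follows. In \S\ref{notation} we collect the results
that we quote. The Whittaker functions are constructed in \S\ref{whit}, and
Theorems~\ref{IA} and~\ref{IB} are proved in \S\ref{ring} and \S\ref{sums}.
In \S\ref{mean} we bound the theta series in mean square against a cusp form.
The proof of Theorem~\ref{IC} is completed in \S\ref{appl}.

\section{Notation and Preliminaries}\label{notation}
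\def\theprop{\arabic{section}.\arabic{prop}}

Let $B$ and $B^-$ be the upper and lower triangular subgroups of $G$, let $U$
be the unipotent radical of $B$, and write $\bb$, $\uu$ for the Lie algebras of
$B$, $U$. Let $w_0$ be the antidiagonal permutation matrix, $E_{ij}$ the matrix
units and $\ee_1,\dots,\ee_N$ the standard row vectors. Put
$\mir=\{g:\ee_Ng=\ee_N\}$. Let $\psi$ be the standard character of
$\QQ\backslash\Ad$, so that $\psi_p$ has kernel $\ZZ_p$, and put
$\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in U$. At each prime, the groups of
integral points have volume $1$. We write $[G]=G(\QQ)\backslash G(\Ad)$, and
$[PG]$ for its quotient by the centre.

Implied constants may depend on $N$, $\varepsilon$ and the bound on the
archimedean parameters. We write $X\preccurlyeq Y$ if $X\ll C^\varepsilon Y$
for every $\varepsilon>0$. For bounded $p$, Theorem~\ref{IB} is trivial and
Theorem~\ref{IC} is the convexity bound, so in their proofs $p$ is large in
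terms of $N$.

\subsection{Whittaker models and zeta integrals}

A function in the Whittaker model of an irreducible generic representation of
$G(\QQ_p)$ is determined by its restriction to $\mir$ \cite{bz}. If the
representation is unitary, then $\|W\|^2=\int_{U\backslash\mir}|W|^2$ is
$G(\QQ_p)$-invariant \cite{be}. There is a constant $\kappa_p\asymp1$ such that
\begin{equation}\label{measure}
\int_{U\backslash G}F(g)\Phi(\ee_Ng)|\det g|\,dg
=\kappa_p\int_{\QQ_p^N}\Phi(x)\int_{U\backslash\mir}F(mg_x)\,dm\,dx,
\end{equation}
where $g_x$ is any matrix with last row $x$ and $|\det g_x|=1$.

Let $\varphi$ be a cusp form with $\psi$-Whittaker coefficient $W_\varphi$, and
$\varphi'$ an automorphic form with $\bar\psi$-coefficient $W_{\varphi'}$. For
$\Re s$ large (for $\Re s>1$, if both are unitary cusp forms) we have
\begin{equation}\label{unfold}
\int_{[G]}\varphi\varphi'(g)\sum_{v\in\QQ^N\setminus0}\Phi(vg)|\det g|^sdg
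=\int_{U(\Ad)\backslash G(\Ad)}W_\varphi W_{\varphi'}(g)\Phi(\ee_Ng)|\det g|^sdg.
\end{equation}
Away from $p$ we always use the \emph{standard data}. Thus $\Phi_\ell$ is the
indicator function of $\ZZ_\ell^N$, $\Phi_\infty(x)=\exp(-\pi|x|^2)$, and the
Whittaker functions are spherical. For parameter $\mu$ they are normalised as
the Jacquet integral times $\prod_{i<j}\zeta_v(1+\mu_i-\mu_j)$, with
$\zeta_\infty=\Gamma_\RR$; this is symmetric in $\mu$. The local integrals in
\eqref{unfold} are then the Rankin--Selberg $L$-factors, up to a constant
depending only on $N$ (\cite{js} at primes, \cite{st} at infinity).

The archimedean parameters of a cusp form satisfy
$|\Re\mu_j|\le\frac12-\frac1{N^2+1}$ \cite{lrs}, and standard and
Rankin--Selberg $L$-functions are $\preccurlyeq1$ on $\Re s=1+\varepsilon$
\cite{li}. The functions
$$\mathcal L(s)=C^{s/2}L_\infty L(\tfrac12+s,\pi),\qquad
\mathcal L_\tau(s)=C^{Ns/2}L_\infty L(\tfrac12+s,\pi\times\tau)$$
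are entire, and have no Euler factor at $p$. The functional equation and the
Phragm\'en--Lindel\"of principle give
\begin{equation}\label{convex}
\mathcal L(s)\preccurlyeq C^{1/4},\qquad
\mathcal L_\tau(s)\preccurlyeq C^{N/4},\qquad\text{for }|\Re s|\le\tfrac12.
\end{equation}

\subsection{Lattices}

Let $\Lambda$ be a lattice of rank $n$ with successive minima
$\lambda_1\le\dots\le\lambda_n$ and dual $\Lambda^*$. We use the classical
estimates $\prod\lambda_i\asymp\mathrm{covol}(\Lambda)$,
$\lambda_n(\Lambda)\lambda_1(\Lambda^*)\asymp1$ and
\begin{equation}\label{count}
\#\{v\in\Lambda:|v|\le t\}\asymp\sum_{v\in\Lambda}\exp(-\pi|v|^2/t^2)
\asymp\prod_{i=1}^n\max(1,t/\lambda_i).
\end{equation}
In particular $T(\Lambda)\gg1$.

\begin{lem}\label{trivial}
If $\Lambda$ has rank $N$ and covolume $1$, and $t\ge1$, then the square of
\eqref{count} is $\ll t^{2N}+t^{2N-2}(T(\Lambda)^N+T(\Lambda^*)^N)$.
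\end{lem}

\begin{proof}
The product equals $t^b/\lambda_1\cdots\lambda_b$ for some $b$, and is
$\asymp t^N$ if $b=N$. If $b\le N/2$ then
$(\lambda_1\cdots\lambda_b)^{-2}\le T(\Lambda)^{2b}\ll T(\Lambda)^N$. If $b>N/2$
then $(\lambda_1\cdots\lambda_b)^{-2}\ll\lambda_N^{2(N-b)}\ll T(\Lambda^*)^N$.
\end{proof}

\section{A pair of Whittaker functions}\label{whit}

The main result of this section is Proposition~\ref{super}, which adapts the
Whittaker function of \cite{ps} so that it can be compared with one in an
unramified representation. Here and in \S\ref{ring} all groups are over
$\QQ_p$, and $v(\cdot)$ is the valuation.

\subsection{Restriction to the mirabolic subgroup}

Put $\rho=r+1=c/N$. For $t\in\RR$, set
$$\g_t=\{X\in\mathbb M_N(\QQ_p):v(X_{ij})+\rho(j-i)\ge t\text{ for all }i,j\},$$
and define $\g_{t+}$ by strict inequalities. Then $\g_t\g_{t'}\subseteq\g_{t+t'}$,
the jumps lie in $\frac1e\ZZ$, and the annihilator of $\g_t$ under
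$\psi(\tr XY)$ is $\g_{(-1-t)+}$. For $t>0$ put $G_t=1+\g_t$ and
$G_{t+}=1+\g_{t+}$. These groups have Iwahori decompositions, and $G_{r+}$
contains $1+p^c\mathbb M_N(\ZZ_p)$. Set
$$\mathfrak l=(\uu\cap\g_{r/2})+\g_{r/2+},\qquad
\UU=1+\mathfrak l=(U\cap G_{r/2})G_{r/2+}.$$
This is our substitute for the group $(U\cap J)H^1$ of \cite{ps}. If $k$ is
odd then $r/2$ is not a jump, so $\UU=G_{r/2}=G_{r/2+}$.

Let $\bn=\sum_iE_{i+1,i}\in\g_{-\rho}$. For $\xi\in(\bn+\bb)\cap\g_{-\rho}$, put
$\psi_\xi(1+X)=\psi(\tr\xi X)$. This is a character of $\UU$, because
$\mathfrak l^2\subseteq\uu^2+\g_{r+}$, and it agrees with $\psi$ on $U\cap\UU$.

\begin{lem}\label{support}
Let $\xi$ be as above, and let $W$ be a function on $G$ such that
$W(ug\kappa)=\psi(u)\psi_\xi(\kappa)W(g)$, for $u\in U$ and $\kappa\in\UU$. Then
$W|_\mir$ is supported on $U(\mir\cap G_{r/2+})$. In particular, an
irreducible generic representation contains $\psi_\xi$ at most once.
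\end{lem}

\begin{proof}
Let $m\in\mir$ with $W(m)\ne0$. Then $\psi_\xi(\kappa)=\psi(m\kappa m^{-1})$ on
$\UU\cap m^{-1}Um$. So $\xi-m^{-1}\bn m$ annihilates
$\mathfrak l\cap m^{-1}\uu m$, and lies in $\mathfrak l^\perp+m^{-1}\bb m$. Hence
there is $\xi'\in\xi+\mathfrak l^\perp$ with $m\xi'm^{-1}\in\bn+\bb$. Since
$\mathfrak l^\perp=(\bb\cap\g_{r/2-\rho})+\g_{(r/2-\rho)+}$, we may write
$$\xi'=\xi''+Y,\qquad\xi''\in(\bn+\bb)\cap\g_{-\rho},\quad Y\in\g_{(r/2-\rho)+}.$$

For a matrix $X$, let $\mathrm R(X)$ be the matrix with $i$-th row
$\ee_NX^{N-i}$. It lies in $U$ if $X\in\bn+\bb$. As
$\mathrm R(m\xi'm^{-1})=\mathrm R(\xi')m^{-1}$, we get $m\in U\,\mathrm R(\xi')$.
Now $\xi''^j\in\g_{-j\rho}$ and $\xi'^j-\xi''^j\in\g_{(r/2-j\rho)+}$. Moving row
$N$ to row $N-j$ raises the filtration index by $j\rho$. Therefore
$\mathrm R(\xi'')\in U\cap\g_0$ and
$\mathrm R(\xi')-\mathrm R(\xi'')\in\g_{r/2+}$, so $m\in UG_{r/2+}$.

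Thus $W|_\mir$ is determined by $W(1)$, which gives the last assertion.
\end{proof}

Let $V$ be the volume of $U\backslash U(\mir\cap G_{r/2+})$. If $W(1)=1$ in
Lemma~\ref{support}, then $\|W\|^2=V$.

\begin{lem}\label{volumes}
We have $V\cdot\vol(U\cap\UU)\asymp1$.
\end{lem}

\begin{proof}
For $0\le h\le N-2$, the $N-1-h$ entries $(j+h,j)$ with $j+h<N$ each
contribute $p^{-\lfloor r/2+\rho h\rfloor-1}$ to $V$. The $N-1-h$ entries
$(i,i+h+1)$ each contribute
$p^{-\lceil r/2-\rho(h+1)\rceil}=p^{\lfloor r/2+\rho h\rfloor+1}$ to
$\vol(U\cap\UU)$.
\end{proof}

\subsection{The supercuspidal representation}

\begin{prop}\label{super}
There exist $\xi=\bn+\sum_{j=1}^Na_jE_{jN}\in\g_{-\rho}$, with $v(a_1)=-c$, and a
function $W$ in the $\psi$-Whittaker model of $\sigma$, such that $W(1)=1$ and
$\UU$ acts on $W$ by $\psi_\xi$.
\end{prop}

\begin{proof}
We start from \cite{ps}, Corollary~3.4 and Theorem~5.8, conjugated by a
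diagonal matrix to match our $\psi$. They provide a simple stratum
$[\mathfrak A,n_0,0,\beta]$ in the sense of \cite{bk}, with
$n_0/e(\mathfrak A)=r$, whose lattice chain is split by the standard basis.
They also provide a Whittaker function $W_1$ of $\sigma$, with $W_1(1)=1$, on
which $H^1(\beta,\mathfrak A)$ acts by a simple character. In particular
$\mathbf U^{n_0+1}(\mathfrak A)$ fixes $W_1$, and $\mathbf U^{n_0}(\mathfrak A)$
acts by $1+X\mapsto\psi(p^{-1}\tr\beta X)$.

\textit{Step 1.} Since the chain is split, there are real numbers $x_i$ with
$$\mathbf U^{n_0+1}(\mathfrak A)=\{1+X:v(X_{ij})+x_j-x_i>r\}.$$
As $W_1(1)\neq0$, the character $\psi$ is trivial on the intersection of this
group with $U$. So it does not contain $1+p^{-1}E_{i,i+1}$, that is,
$x_{i+1}-x_i\le\rho$. It follows that $B^-\cap G_{r+}$ is contained in
$\mathbf U^{n_0+1}(\mathfrak A)$. Average $W_1$ over $U\cap G_{r+}$, on which
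$\psi$ is trivial. By the Iwahori decomposition, the result $W_2$ is fixed by
$G_{r+}$, and $W_2(1)=1$.

\textit{Step 2.} The group $G_{r/2+}/G_{r+}$ is abelian, so some
eigencomponent $W_3$ of $W_2$ has $W_3(1)\ne0$. Its character is
$1+X\mapsto\psi(\tr\xi X)$ with $\xi\in\g_{-\rho}$. This agrees with $\psi$ on
$U\cap G_{r/2+}$, so we may choose $\xi\in\bn+\bb$. It is fixed by $G_{r/2}$,
since $[G_{r/2},G_{r/2+}]\subseteq G_{r+}$. Averaging $W_3$ against $\bar\psi$
over $U\cap G_{r/2}$ therefore gives a $\psi_\xi$-eigenvector of $\UU$, with the
same value at $1$.

The matrix $u$ whose $j$-th column is the first column of $\xi^{j-1}$ lies in
$U\cap\g_0$, so it normalises $\UU$. Also $u^{-1}\xi u-\bn$ is supported in the
last column. After translating by $u^{-1}$ and rescaling, we have $\xi$ and
$W$ of the required form.

\textit{Step 3.} The irreducible representation $\sigma$ contains both
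$\psi_\xi|_{G_r}$ and the above character of $\mathbf U^{n_0}(\mathfrak A)$, so
these intertwine. By duality, $\xi+\g_{(-\rho)+}$ meets a conjugate of
$p^{-1}\beta\mathbf U^1(\mathfrak A)$. Every element of the latter set has
determinant of valuation $-N\rho=-c$. On $\xi+\g_{(-\rho)+}$ the determinant is
constant modulo $p^{1-c}$. Hence $a_1=\pm\det\xi$ has valuation $-c$.
\end{proof}

\subsection{The unramified principal series}

For $s\in\CC^N$, let $I_p(s)$ be the representation obtained by normalised
induction from the character $|b|^s=\prod|b_{ii}|^{s_i}$ of $B$. Since
$\psi_\bn$ is trivial on $B^-\cap\UU$, there is $f_s\in I_p(s)$ supported on
$Bw_0\UU=Bw_0(U\cap\UU)$, with
$$f_s(w_0\kappa)=\psi_\bn(\kappa)^{-1},\qquad\forall\kappa\in\UU.$$
Let $W_s$ be its Jacquet integral $\int_Uf_s(w_0ug)\psi(u)du$, divided by
$\vol(U\cap\UU)$. Then $W_s(1)=1$, and $\UU$ acts on $W_s$ by $\psi_\bn^{-1}$.
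The characters $\psi_\xi$ and $\psi_\bn$ agree on $\mir\cap\UU$, because
$\xi-\bn$ is supported in the last column. So Lemma~\ref{support} gives
\begin{equation}\label{same}
W_s|_\mir=\overline W|_\mir .
\end{equation}
For $\Re s=0$, computing on the open cell and using Lemma~\ref{volumes}, we get
\begin{equation}\label{normf}
\|f_s\|^2\asymp\vol(U\cap\UU)\asymp V^{-1}.
\end{equation}

\section{A finite local ring}\label{ring}

In this section we prove Theorem~\ref{IA}. The point is that a commutative
group moves the last row transitively, and acts on both $W$ and $W_s$ by
characters.

\begin{defi}\label{primitive}
Let $A$ be a commutative local $\Fp$-algebra of dimension $D\in\{2,3\}$, with
residue field $\Fp$, and let $\chi$ be a character of $A^\times$, extended by
zero to $A$. The pair $(A,\chi)$ is \emph{primitive} if there is
$\omega\in A$, annihilated by the maximal ideal, such that
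$\chi(1+z\omega)=\exp(2\pi iz/p)$ for all $z\in\Fp$.
\end{defi}

Put $D=2$ if $k$ is odd, and $D=3$ otherwise. In the second case $e=N$, and
$N$ is odd. In both cases $r/2\notin\ZZ$. Set
$$\nn=\Bigl\{\sum_{i=1}^{N-1}y_i\bn^i:v(y_i)\ge\tfrac r2+\rho i\Bigr\},\qquad
\nn^+=\nn\cap\g_{r/2+},\qquad\OO=\ZZ_p\oplus\nn .$$
Then $\nn\subset\g_{r/2}$ and $\OO$ is a commutative ring. We identify
$\QQ_p[\bn]$ with $\QQ_p^N$ by $Y\mapsto\ee_NY=(y_{N-1},\dots,y_0)$. If $D=2$
then $\nn^+=\nn$. If $D=3$ then $\frac r2+\rho i$ is an integer only for
$i=\frac{N-1}2$, so $\nn^+$ has index $p$ in $\nn$.

\begin{lem}\label{eigen}
The group $\OO^\times$ fixes $W_s$ and acts on $W$ by a unitary character
$\Omega$. This is trivial on $\ZZ_p^\times$, and
$\Omega(1+Y)=\psi(a(Y))$ for $Y\in\nn^+$, where
$a(Y)=\sum_{i=1}^{N-1}a_{N-i}y_i$.
\end{lem}

\begin{proof}
The group $\ZZ_p^\times$ acts trivially on both functions. An element of
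$1+\nn$ is lower unipotent, normalises $\UU$ and fixes $\psi_\bn$. So it fixes
$f_s$, and hence $W_s$. On $1+\nn^+\subset\UU$, the action on $W$ is by
$\psi_\xi$, and $\tr\xi Y=a(Y)$. This completes the case $D=2$.

Let $D=3$, $i=\frac{N-1}2$ and $Y\in\nn$. Put $Y'=y_i\xi^i\in\g_{r/2}$. Then
$1+Y'$ normalises $\UU$ and fixes $\psi_\xi$, so it acts on $W$ by a scalar, by
Lemma~\ref{support}. Since $c$ is prime to $N$, we have
$\xi\equiv\bn+a_1E_{1N}$ modulo $\g_{(-\rho)+}$. Any product of $i$ factors
$\bn$ or $E_{1N}$ which involves $E_{1N}$ lies in $\uu$. Hence
$Y-Y'\in\mathfrak l$, and $1+Y\in(1+Y')\UU$ acts on $W$ by a scalar.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IA}]
\textit{Step 1.} We construct $A$ and $\chi$. The character $\Omega$ is trivial
on $1+(\nn\cap\g_{r+})$, and $\nn^3\subset\g_{r+}$. So
$Y\mapsto\Omega(1+Y+\frac12Y^2)$ is an additive character of $\nn$. We write it
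as $\psi(\alpha(Y))$, with $\alpha:\nn\to\QQ_p$ linear. On $\nn^+$ we have
$\alpha\equiv a$ modulo $\ZZ_p$.

If $Y\in\nn\cap\g_t$ then $v(a(Y))\ge t-\rho$. Applying this to $pY\in\nn^+$
gives $v(\alpha(Y))\ge-1-\frac r2$ for all $Y\in\nn$. Since $v(a_1)=-c$, every
valuation allowed by this bound is taken by $a$ on multiples of $\bn^{N-1}$ in
$\nn^+$. Thus
\begin{equation}\label{image}
\alpha(\nn)=\alpha(\nn^+)=p^{-\lceil r/2\rceil}\ZZ_p .
\end{equation}
Now put
$$\lat=\ZZ_p\oplus\{Y\in\nn:\alpha(Y)\in p^{-1}\ZZ_p\},\qquad
\mathfrak a=p\ZZ_p\oplus\{Y\in\nn^+:\alpha(Y)\in\ZZ_p\}.$$
Since $\nn^2\subset\g_r$ and $\nn\nn^+\subset\g_{r+}$, we see that $\lat$ is a
subring of $\OO$ and $\mathfrak a$ is an ideal of $\lat$. Also
\begin{equation}\label{between}
p^c\ZZ_p^N\subseteq\mathfrak a\subset\lat\subseteq\ZZ_p^N.
\end{equation}
By \eqref{image}, $A=\lat/\mathfrak a$ is a local $\Fp$-algebra of dimension
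$D$. By Lemma~\ref{eigen}, $\Omega$ is trivial on $1+\mathfrak a$, so
$\Omega^{-1}$ induces a character $\chi$ of $A^\times$. The image of
$(pa_1)^{-1}\bn^{N-1}$ is killed by the maximal ideal, and one of its multiples
serves as $\omega$. So $(A,\chi)$ is primitive.

\textit{Step 2.} We compute $\vol(\lat)$. Let $i$ run from $0$ to $N-1$. If
$D=2$, the classes of $\frac r2+\rho i$ modulo $1$ run evenly over the odd
multiples of $\frac1{2e}$. If $D=3$, they run over the multiples of $\frac1N$.
Therefore
$$\sum_{i=0}^{N-1}\Bigl\lceil\frac r2+\rho i\Bigr\rceil
=\frac{cN-N}2+\frac{N-(D-2)}2=\frac{cN}2-\frac D2+1 .$$
Removing the term $i=0$ gives $\vol(\OO)=C^{-N/2}p^{D/2-1+\lceil r/2\rceil}$. By
\eqref{image}, $\lat$ has index $p^{\lceil r/2\rceil-1}$ in $\OO$. Hence
$\vol(\lat)=C^{-N/2}p^{D/2}$.

\textit{Step 3.} The function $\Phi_p$ is supported on $\lat^\times$. In
\eqref{measure}, take for $g_x$ the element of $\lat^\times$ with last row $x$.
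Lemma~\ref{eigen} and \eqref{same} give
$$W(mg_x)W_s(mg_x)\Phi_p(x)=|W(m)|^2,\qquad\forall m\in\mir,$$
and $|\det m|=1$ where this is non-zero. So the zeta integral equals
$Z_p=\kappa_pV\vol(\lat^\times)$.
\end{proof}

\section{A note on short character sums}\label{sums}

This section is independent of the previous two, and contains the proof of
Theorem~\ref{IB}. We let $\eta>0$ be small, and fix it at the end. The constants
in $O(\eta)$ depend only on $N$. Note that $Q=R^N=p^{D/2}$. The hypotheses say
that
\begin{equation}\label{minima}
\lambda_1(\Lambda)\ge p^{-\eta},\qquad\lambda_1(\Lambda_1)\ge p^{1/N-\eta},\qquad
\lambda_1(\Lambda_2)\ge R^2p^{-\eta}.
\end{equation}
In particular, a ball of radius $t\ge1$ contains $\ll p^{O(\eta)}t^N$ points of
$\Lambda$. Put $M=\lceil p^{1/100N}\rceil$ and $\delta_0=1/4000N$. For $\mu\in A$,
set
$$\Sigma(\mu)=\sum_{b=1}^M\chi(\mu+b),\qquad
\Gamma_\mu=\{(v,w)\in\Lambda^2:\bar v=\mu\bar w\},$$
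and let $\nu(\mu)$ be the number of $(v,w)\in\Gamma_\mu$ with
$|v|,|w|\le Rp^{2\eta}$.

\begin{lem}\label{moment}
The number of $\mu\in A$ with $|\Sigma(\mu)|>Mp^{-\delta_0}$ is
$\ll p^{D-1+1/20}$.
\end{lem}

\begin{proof}
Let $j=100N$, so that $M^j\ge p$. Write $\gamma\in\Fp$ for the residue of $\mu$.
If $\gamma+b\ne0$ then
$$\chi(\mu+z\omega+b)=\chi(\mu+b)\exp\bigl(2\pi iz(\gamma+b)^{-1}/p\bigr).$$
Expand $\sum_\mu|\Sigma(\mu)|^{2j}$, replace $\mu$ by $\mu+z\omega$ and average
over $z$. The sum is then at most $p^{D-1}$ times the number of
$(\gamma,b_1,\dots,b_{2j})$ with
$$\sum_{i\le j}(\gamma+b_i)^{-1}=\sum_{i>j}(\gamma+b_i)^{-1}.$$
Unless the last $j$ of the $b_i$ are a permutation of the first $j$, there are
at most $2j$ solutions $\gamma$. Hence
$$\sum_\mu|\Sigma(\mu)|^{2j}\ll p^{D-1}(pM^j+M^{2j})\ll p^{D-1}M^{2j},$$
and $2j\delta_0=1/20$.
\end{proof}

Call $\mu$ \emph{exceptional} if $\lambda_1(\Gamma_\mu)\le R^{3/5}$.

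\begin{lem}\label{mult}
If $\mu$ is not exceptional then $\nu(\mu)\ll p^{6/7+O(\eta)}$. The sum of
$\nu(\mu)$ over the exceptional $\mu$ is $\ll Q^{19/10}p^{O(\eta)}$.
\end{lem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_{2N}$ be the successive minima of $\Gamma_\mu$, and
put $m(t)=\prod\max(1,t/\lambda_i)$. By \eqref{count},
$\nu(\mu)\ll p^{O(\eta)}m(R)$. By \eqref{minima}, the map $(v,w)\mapsto w$ is
injective on the points of $\Gamma_\mu$ of length at most $\frac13R^2p^{-\eta}$.
Hence $m(R^2)\ll Q^2p^{O(\eta)}$.

Write $\lambda_1=R^u$. If $u\ge1$ then $m(R)=1$, so suppose that $u<1$. The
function $\log m(t)$ is convex in $\log t$, and vanishes at $t=R^u$.
Interpolating between $R^u$ and $R^2$, we obtain
\begin{equation}\label{interp}
\nu(\mu)\ll p^{O(\eta)}Q^{2(1-u)/(2-u)}=p^{O(\eta)}Q^{1-u/(2-u)}.
\end{equation}
If $u>3/5$, the power of $Q$ here is at most $Q^{4/7}\le p^{6/7}$. This proves
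the first assertion.

Now let $\mu$ be exceptional, and let $x=(v,w)$ be a shortest non-zero vector
of $\Gamma_\mu$. We have $w\ne0$, since otherwise $v\in\Lambda_2$. As
$|w|\le R^{3/5}\le p^{9/10N}$, \eqref{minima} shows that $\bar w$ is a unit.
Thus $x$ determines $\mu$. Since $u/(2-u)\ge u/2$, \eqref{interp} gives
$\nu(\mu)\ll p^{O(\eta)}Q|x|^{-N/2}$. Finally, the sum of $|x|^{-N/2}$ over the
non-zero $x\in\Lambda^2$ of length at most $R^{3/5}$ is
$\ll p^{O(\eta)}(R^{3/5})^{3N/2}=p^{O(\eta)}Q^{9/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IB}]
Let $S$ be the sum in question, and let $\mathcal W$ be the set of
$w\in\Lambda$ with $|w|\le R/M^2$ and $\bar w\in A^\times$. By Minkowski's
theorem and \eqref{minima}, there is $w_1\in\Lambda$ of length $O(1)$ with
$\bar w_1$ a unit. For every $w$, one of $\bar w$ and $\bar w+\bar w_1$ is a
unit. So \eqref{count} gives $|\mathcal W|\gg QM^{-2N}\gg Qp^{-1/50}$.

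For $w\in\mathcal W$ and $1\le b\le M$, replace $v$ by $v+bw$ in $S$. Since
$|bw|\le R/M$, we may undo the shift in the Gaussian with total error
$O(p^{O(\eta)}Q/M)$. The terms with $|v|>Rp^{2\eta}$ are negligible. We average
over $b$ and $w$, and use
$\chi(\bar v+b\bar w)=\chi(\bar w)\chi(\bar v/\bar w+b)$, to get
$$|S|\le\frac1{M|\mathcal W|}\sum_{|v|\le Rp^{2\eta}}\ \sum_{w\in\mathcal W}
|\Sigma(\bar v/\bar w)|+O(p^{O(\eta)}Q/M).$$
The pairs with $|\Sigma(\bar v/\bar w)|\le Mp^{-\delta_0}$ contribute
$\ll Qp^{-\delta_0+O(\eta)}$. By Lemmas~\ref{moment} and~\ref{mult}, the other
pairs contribute
$$\ll p^{O(\eta)}\,\frac{Q^{19/10}+p^{D-1+1/20+6/7}}{Qp^{-1/50}}
\ll Qp^{-1/15+O(\eta)},$$
since $p^D=Q^2$ and $Q\ge p$. So $S\ll Qp^{-\delta_0+O(\eta)}$, and it remains to
take $\eta$ small enough.
\end{proof}

\section{The mean square of a theta series}\label{mean}

We return to the global situation, with $\eta$ as in Theorem~\ref{IB}. Let
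$\varphi\in\pi$ be the cusp form whose Whittaker function is $W$ at $p$ and is
standard elsewhere. Let $\Phi$ be $\Phi_p$ at $p$ and standard elsewhere. For
$g\in G(\Ad)$, put
$$S(g)=\sum_{v\in\QQ^N}\Phi(vg),\qquad y(g)=C^{N/2}|\det g|.$$
Our aim in this section is Corollary~\ref{period}. For a lattice
$\lat'\subset\QQ_p^N$, set
$$\Lambda_g(\lat')=\{vg_\infty:v\in\QQ^N,\ vg_p\in\lat',\
vg_\ell\in\ZZ_\ell^N\text{ for }\ell\ne p\}.$$
This is a lattice in $\RR^N$ of covolume $|\det g|/\vol(\lat')$. The centre of
$G(\Ad)$ only rescales it.

\begin{lem}\label{siegel}
If $p^c\ZZ_p^N\subseteq\lat'\subseteq p^{-c}\ZZ_p^N$ then
$$\int_{[PG]}|\varphi(g)|^2\bigl(1+T(\Lambda_g(\lat'))^N
+T(\Lambda_g(\lat')^*)^N\bigr)dg\preccurlyeq V.$$
\end{lem}

\begin{proof}
Apply \eqref{unfold} to $\varphi$ and $\bar\varphi$, with $s=1+\varepsilon$ and
the indicator function of $\lat'$ at $p$. The places other than $p$ contribute
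$\preccurlyeq1$. At $p$, write $g=u\,\mathrm{diag}(t_1,\dots,t_N)\kappa$ with
$\kappa\in G(\ZZ_p)$. Since $W$ is fixed by $1+p^c\mathbb M_N(\ZZ_p)$, the
integrand vanishes unless $|t_i/t_{i+1}|\le p^c$ for all $i$ and
$|t_N|\le p^c$. So $|\det g|^\varepsilon\le C^{N^2\varepsilon}$ on its support.
By \eqref{measure} and the invariance of $\|W\|$, the local integral is
$\ll C^{N^2\varepsilon}V\vol(\lat')$.

On the left of \eqref{unfold}, keep only a shortest vector of
$\Lambda_g(\lat')$ and integrate over the centre. This gives the lower bound
$$\gg\int_{[PG]}|\varphi(g)|^2
\bigl(\vol(\lat')\,T(\Lambda_g(\lat'))^N\bigr)^{1+\varepsilon}dg.$$
As $T\gg1$, we have proved the bound for the first two terms.

For the third, apply the same argument to $\varphi({}^{t}g^{-1})$, which lies
in the contragredient of $\pi$, and to the dual of $\lat'$. This form is
standard away from $p$ and has the same $L^2$-norm as $\varphi$. Comparing
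residues at $s=1$ in \eqref{unfold} shows that its Whittaker function at $p$
also has square norm $V$.
\end{proof}

\begin{prop}\label{slice}
Let $Q=p^{D/2}$. For $p^{-\eta/2}\le y\le p^{\eta/2}$, the integral of
$|\varphi S|^2$ over $\{g\in[G]:y(g)=y\}$ is $\preccurlyeq VQ^2p^{-\eta}$.
\end{prop}

\begin{proof}
By Theorem~\ref{IA}, $\Lambda_g(\lat)$ has covolume $y/Q$. After rescaling it
to covolume $1$, we see that $S(g)$ is the sum in Theorem~\ref{IB}, with
$R'=(Q/y)^{1/N}$. The three lattices there come from $\lat$, its maximal ideal
and $\mathfrak a$. By \eqref{between}, Lemma~\ref{siegel} applies to each.

Where the three values of $T$ are at most $p^\eta$, we have
$|S(g)|^2\ll Q^2p^{-2\eta}$. The complement has $|\varphi|^2$-mass
$\preccurlyeq Vp^{-N\eta}$. By Lemmas~\ref{trivial} and~\ref{siegel}, it
contributes
$$\preccurlyeq V\bigl((Q/y)^2p^{-N\eta}+(Q/y)^{2-2/N}\bigr)
\ll VQ^2\bigl(p^{\eta-N\eta}+p^{\eta-2/N}\bigr)\ll VQ^2p^{-\eta}.\qedhere$$
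\end{proof}

Since $Z_p\asymp VC^{-N/2}Q$, the Cauchy--Schwarz inequality now gives:

\begin{cor}\label{period}
Let $1\le Y\le p^{\eta/2}$, and let $\Psi\in L^2([G])$ be supported where
$Y^{-1}\le y(g)\le Y$. Then
$$Z_p^{-1}\int_{[G]}\varphi(g)\Psi(g)S(g)|\det g|^{1/2}dg
\preccurlyeq C^{N/4}p^{-\eta/2}Y^{1/2}\,V^{-1/2}\|\Psi\|.$$
\end{cor}

\section{Application to $L$-functions}\label{appl}

We now prove Theorem~\ref{IC}, by two choices of $\Psi$ in
Corollary~\ref{period}.

\subsection{Preparation}

Put $X=p^{\eta/4N}$. Fix a smooth function $\phi$ on $\RR$, supported in
$[-1,1]$ and with integral $1$, and set
$$b(w)=\frac{X^w-X^{-w}}w\int_\RR\phi(t)\exp(tw)\,dt.$$
This is entire, of exponential type at most $\log3X$, and decays rapidly in
vertical strips. Suppose that $F$ is holomorphic in $|\Re w|\le\frac14$, and is
bounded there by $K$ times a fixed polynomial in $|w|$. Then
\begin{equation}\label{pick}
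\frac1{2\pi i}\int_{\Re w=0}F(w)b(w)\,dw=F(0)+O(KX^{-1/4}).
\end{equation}
To see this, move the contour to $\Re w=\frac14$, and then move the term with
$X^w$ to $\Re w=-\frac14$.

Let $\zeta^*(w)=\Gamma_\RR(w)(1-p^{-w})\zeta(w)$. For $s\in\CC^N$, let $F_s$ be
the vector in the adelic principal series given by
$$F_s=\vol(U\cap\UU)^{-1}\prod_{i<j}\zeta^*(1+s_i-s_j)\cdot
f_s\otimes\bigotimes_{v\ne p}f^\circ_{s,v},$$
where $f_{s,v}^\circ$ is spherical with value $1$ at the identity. Let $E_s$ be
its Eisenstein series. The $\bar\psi$-Whittaker coefficient of $E_s$ is $W_s$
at $p$ and is standard elsewhere.

The global intertwining operators satisfy $M(w,s)F_s=F_{ws}$, for $w\in S_N$.
Indeed, for $s$ in general position, the two sides are proportional by
Lemma~\ref{support}. Their Eisenstein series have the same Whittaker
coefficient on $G(\RR)$, by the functional equation and the symmetry of the
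standard data, so they are equal.

Put $P(s)=\prod_{i\ne j}(s_i-s_j)(1+s_i-s_j)$, so that $P(s)F_s$ is entire. For
$h$ entire and rapidly decreasing in vertical strips, define
$$\Psi_h=\frac1{(2\pi i)^N}\int h(s)P(s)C^{(s_1+\dots+s_N)/2}E_s\,ds,$$
where $\Re s$ is fixed in the cone of absolute convergence.

\begin{lem}\label{norm}
We have $\|\Psi_h\|^2\ll V\int_{\Re s=0}|h(s)|^2|ds|$.
\end{lem}

\begin{proof}
The function $\Psi_h$ is a pseudo-Eisenstein series. Let $\mathcal F(s)$ be
the section $h(s)P(s)C^{\sum s_j/2}F_s$. By \cite{mw}~II.2.1,
$\|\Psi_h\|^2$ is a constant times
$$\int\sum_{w\in S_N}\langle M(w,s)\mathcal F(s),\mathcal F(-w\bar s)\rangle\,ds.$$
Since $M(w,s)F_s=F_{ws}$, the integrand is entire and rapidly decreasing, and
we may move the contour to $\Re s=0$. There
$P(s)\prod_{i<j}\zeta^*(1+s_i-s_j)$ is bounded, so \eqref{normf} gives
$\|P(s)F_s\|^2\ll V$. The Lemma follows by Cauchy--Schwarz.
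\end{proof}

\subsection{The standard $L$-function}

Let $z\in\CC^N$ with $|z_j|=j/4N$, and take $h(s)=\prod_jb(s_j-z_j)$. Adding $w$
to every $s_j$ multiplies $C^{\sum s_j/2}E_s(g)$ by $y(g)^w$, and does not
change $P(s)$. Letting $\Re w\to\pm\infty$, we see that $\Psi_h$ is supported
where $|\log y(g)|\le N\log3X$. So we may take $Y=(3X)^N$, which is at most
$p^{\eta/2}$ for large $p$. Lemma~\ref{norm} gives
$\|\Psi_h\|\preccurlyeq V^{1/2}X^{N/4}$.

By \eqref{unfold} and Theorem~\ref{IA}, the left side in Corollary~\ref{period}
is a non-zero constant, depending only on $N$, times
$$\mathcal I=\frac1{(2\pi i)^N}\int h(s)P(s)\prod_{j=1}^N\mathcal L(s_j)\,ds.$$
(We unfold with $\Re s$ far out in the direction $(1,\dots,1)$; the resulting
integrand is entire.) Hence
$$\mathcal I\preccurlyeq C^{N/4}p^{-\eta/2}X^N=C^{N/4}p^{-\eta/4}.$$
On the other hand, we may move to $\Re s=\Re z$ and apply \eqref{pick} in each
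variable. With \eqref{convex}, this gives
$$\mathcal I=P(z)\prod_j\mathcal L(z_j)+O(C^{N/4+\varepsilon}X^{-1/4}).$$
Our choice of the $|z_j|$ ensures that $|P(z)|\gg1$. Therefore
$$\prod_j\mathcal L(z_j)\preccurlyeq C^{N/4}p^{-\eta/16N}.$$
The mean of the left side over the torus $|z_j|=j/4N$ is $\mathcal L(0)^N$. Since
$L_\infty(\frac12,\pi)^{-1}\ll1$, we obtain the first bound of
Theorem~\ref{IC}, with $\delta=\eta/16N^2$.

\subsection{Rankin--Selberg $L$-functions}

The representation $\tau_p$ is generic and unramified, so it is an irreducible
principal series $I_p(s)$. Let $\varphi'\in\tau$ be the cusp form whose
$\bar\psi$-Whittaker function is $W_s$ at $p$ and is standard elsewhere. By
\eqref{same}, $\|W_s\|^2=V$, so the proof of Lemma~\ref{siegel} gives
$\int_{[PG]}|\varphi'|^2\preccurlyeq V$. Take
$$\Psi(g)=\varphi'(g)\cdot\frac1{2\pi i}\int_{\Re w=0}b(w)\,y(g)^w\,dw .$$
This is supported where $|\log y(g)|\le\log3X$, and
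$\|\Psi\|\preccurlyeq V^{1/2}$. By \eqref{unfold}, Theorem~\ref{IA} and
Corollary~\ref{period},
$$\int_{\Re w=0}\mathcal L_\tau(w)b(w)\,dw\preccurlyeq C^{N/4}p^{-\eta/2}X^{1/2}.$$
Now \eqref{pick} and \eqref{convex} give
$\mathcal L_\tau(0)\preccurlyeq C^{N/4}p^{-\eta/16N}$. The reciprocal of the
archimedean factor is again bounded, and the proof of Theorem~\ref{IC} is
complete.

\begin{thebibliography}{99}\small
\bibitem{abn} E.~Assing, V.~Blomer, P.~D.~Nelson, Local analysis of the
Kuznetsov formula and the density conjecture, arXiv:2404.05561.
\bibitem{be} J.~Bernstein, $P$-invariant distributions on $\GL(N)$ and the
classification of unitary representations of $\GL(N)$ (non-archimedean case),
Lecture Notes in Math.\ 1041 (1984).
\bibitem{br} J.~Bernstein, A.~Reznikov, Subconvexity bounds for triple
$L$-functions and representation theory, Ann.\ of Math.\ 172 (2010).
\bibitem{bz} I.~N.~Bernstein, A.~V.~Zelevinsky, Induced representations of
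reductive $p$-adic groups I, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 10 (1977).
\bibitem{bl} V.~Blomer, Epstein zeta-functions, subconvexity, and the purity
conjecture, J.\ Inst.\ Math.\ Jussieu 19 (2020).
\bibitem{bur} D.~A.~Burgess, On character sums and primitive roots, Proc.\
London Math.\ Soc.\ 12 (1962).
\bibitem{bu} C.~J.~Bushnell, Hereditary orders, Gauss sums and supercuspidal
representations of $\GL_N$, J.\ reine angew.\ Math.\ 375/376 (1987).
\bibitem{bk} C.~J.~Bushnell, P.~C.~Kutzko, \emph{The admissible dual of $\GL(N)$
via compact open subgroups}, Ann.\ of Math.\ Studies 129 (1993).
\bibitem{dfi} W.~Duke, J.~Friedlander, H.~Iwaniec, The subconvexity problem for
Artin $L$-functions, Invent.\ Math.\ 149 (2002).
\bibitem{hn1} Y.~Hu, P.~D.~Nelson, Subconvex bounds for $U_{n+1}\times U_n$ in
horizontal aspects, arXiv:2309.06314.
\bibitem{hn2} Y.~Hu, P.~D.~Nelson, The subconvexity bound for standard
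$L$-function in level aspect, arXiv:2503.12310.
\bibitem{js} H.~Jacquet, J.~Shalika, On Euler products and the classification
of automorphic representations I, Amer.\ J.\ Math.\ 103 (1981).
\bibitem{ko} S.~V.~Konyagin, Estimates of character sums in finite fields,
Math.\ Notes 88 (2010).
\bibitem{km} R.~Kurinczuk, N.~Matringe, Test vectors for local cuspidal
Rankin--Selberg integrals, Nagoya Math.\ J.\ 233 (2019).
\bibitem{li} X.~Li, Upper bounds on $L$-functions at the edge of the critical
strip, Int.\ Math.\ Res.\ Not.\ (2010).
\bibitem{lrs} W.~Luo, Z.~Rudnick, P.~Sarnak, On the generalized Ramanujan
conjecture for $\GL(n)$, Proc.\ Sympos.\ Pure Math.\ 66, Part 2 (1999).
\bibitem{ma} S.~Marshall, Subconvexity for $L$-functions on
$\mathrm U(n)\times\mathrm U(n+1)$ in the depth aspect, arXiv:2309.16667.
\bibitem{mv} P.~Michel, A.~Venkatesh, The subconvexity problem for $\GL_2$,
Publ.\ Math.\ IH\'ES 111 (2010).
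\bibitem{mi} P.~Mitra, The subconvexity problem for symmetric square
$L$-functions in level aspect, arXiv:2609.04155.
\bibitem{mw} C.~M\oe glin, J.-L.~Waldspurger, \emph{Spectral decomposition and
Eisenstein series}, Cambridge Tracts in Math.\ 113 (1995).
\bibitem{ne} P.~D.~Nelson, Bounds for standard $L$-functions, arXiv:2109.15230.
\bibitem{ps} V.~Paskunas, S.~Stevens, On the realisation of maximal simple
types and epsilon factors of pairs, Amer.\ J.\ Math.\ 130 (2008). Numbering as
in the preprint of March 2006.
\bibitem{sa} P.~Sarnak, Fourth moments of Gr\"ossencharakteren zeta functions,
Comm.\ Pure Appl.\ Math.\ 38 (1985).
\bibitem{st} E.~Stade, Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and
generalized Barnes integrals, Israel J.\ Math.\ 127 (2002).
\bibitem{yang} L.~Yang, Weyl subconvexity for $\GL_2$ with simple
supercuspidal ramification, arXiv:2608.04982.
\end{thebibliography}
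\end{document}
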